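# Purely Absolutely Continuous Spectrum at High Energies for Planar Quasi-periodic Schrödinger Operators with Fixed Diophantine Frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V$ in $L_2(\mathbb R^2)$, where $V$ is a quasi-periodic trigonometric polynomial. We assume that the frequencies obey two explicit Diophantine inequalities and that parallel frequencies of $V$ are commensurate. We prove that the spectrum of $H$ is purely absolutely continuous above some energy. The number of frequencies and the size of $V$ are arbitrary, and no further frequencies and no phases are excluded. The theorem covers the operator studied by Karpeshina and Shterenberg, optical quasicrystals of every rotational order, and twisted bilayers. The proof is a multiscale analysis in momentum space. Its new ingredient is that the resonant sets contain no algebraic arcs of small degree, so that resonances can be counted by the Pila–Wilkie method.

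**Contents.** 1. Introduction. 2. Preliminary Remarks. 3. Step I. 4. Step II. 5. Induction. 6. Proof of Absolute Continuity of the Spectrum. 7. Appendices. 8. List of the main notations.

## 1. Introduction

This paper concerns the operator
$$H=-\Delta+V(x)\tag{1.1}$$
in $L_2(\mathbb R^2)$ with a real quasi-periodic potential
$$V(x)=\sum_{n\in\mathbb Z^l,\ |n|\le Q}V_ne^{i\langle p_n,x\rangle},\qquad p_n=n_1\omega_1+\dots+n_l\omega_l,\quad \omega_j\in\mathbb R^2 .\tag{1.2}$$
The number $l$ of basic frequencies is arbitrary. Our three assumptions are listed at the start of Section 2.

In dimension one the high energy region is well understood. For analytic potentials with Diophantine frequencies, Dinaburg and Sinai [7] found absolutely continuous spectrum there, and Eliasson [8] proved that there is no other spectrum. For periodic potentials the spectrum is purely absolutely continuous in every dimension, by the theorem of Thomas [19].

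For quasi-periodic potentials in higher dimensions, the published results are analogues of [7].

- Karpeshina and Shterenberg [12] treated (1.1) with frequencies in $2\pi(\mathbb Z^2+\alpha\mathbb Z^2)$, $\alpha$ Diophantine. They built generalized eigenfunctions close to plane waves and showed that the absolutely continuous spectrum contains a semiaxis.
- Karpeshina, Parnovski and Shterenberg [11] extended this to all dimensions and any $l$. They must remove a null set of frequencies, which is not explicit and depends on the coefficients $V_n$.
- Krüger [13] obtained an absolutely continuous component for lattice operators.

These constructions discard a set of resonant momenta of positive measure. They therefore leave room for singular spectrum at arbitrarily high energies, and the question of complete absolute continuity is raised in [11]. Shi [18] excluded eigenvalues in a range of low energies for most frequencies.

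We prove the planar analogue of Eliasson's high energy theorem for the potentials (1.2). Our results are as follows.

1. **Main theorem** (Theorem 6.3). *Under conditions 1)–3) of Section 2 there is $\lambda_*$ such that the spectrum of $H$ in $(\lambda_*,\infty)$ is purely absolutely continuous. The same $\lambda_*$ serves for every phase, that is, for all potentials with coefficients $V_ne^{i\langle n,\vartheta\rangle}$, $\vartheta\in\mathbb R^l$.*

2. The operator of [12] satisfies our conditions. By item 1 and the theorem of [12], its spectrum above some energy fills the whole semiaxis and has no singular part.

3. The main theorem applies to every finite sum $\sum a_j\cos(\langle\xi_j,x\rangle+\vartheta_j)$ with pairwise non-parallel wave vectors $\xi_j$ that have algebraic coordinates. This includes the optical quasicrystals of any rotational order. It also applies to twisted bilayers at every Diophantine twist angle (Remark 2.1). These families have measure zero in the space of frequencies, so theorems for generic frequencies say nothing about them.

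4. At every high energy and every large scale $L$, the set of resonant momenta contains no arc of diameter $e^{-\sqrt L}$ of any algebraic curve of a prescribed degree (Theorem 5.2). This holds for all momenta, including those in the diffraction zones.

The result is limited to dimension two and to finite Fourier sums. We do not know whether condition 3), which is also assumed in [12], is necessary. We do not address the absence of gaps beyond item 2.

Let us describe the method. We run a multiscale analysis at fixed energy for the fiber operators on $\mathbb Z^l$. Its analytic part descends from the Cartan-type arguments of Bourgain, Goldstein and Schlag [5] and Bourgain [4]. Such arguments need a box of size $L$ to contain far fewer than $L$ resonant sites, or resonant sites at well separated scales. In [4], [5], [11] this is arranged by removing frequencies. Cao, Shi and Zhang [6] work at a fixed frequency, with a one-dimensional phase. In [12] the count comes from convexity of the isoenergetic curve, which is enough for $l=4$. For large $l$ convexity is not enough: a bounded arc of a parabola can contain many more than $L$ points $p_n$ with $|n|\le L$.

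The method of Bombieri–Pila [3] and Pila–Wilkie [16] shows that algebraic arcs of bounded degree are the only obstruction. The difficulty is that the free isoenergetic curve is a circle, which is algebraic. We show that a nonconstant potential destroys this property. Near a diffraction direction the perturbed curve is described by the quasimomentum of a Hill operator, and the high energy expansion of that quasimomentum diverges. A multiplicity estimate makes this quantitative along the whole curve. The absence of algebraic arcs then passes from each scale to the next.

Combining a counting theorem with functional transcendence is modelled on Pila and Zannier [17]. Multiplicity estimates through invariant ideals are familiar from Nesterenko [15].

To finish, we show that finite volume approximations of the spectral measures converge in total variation. Here we combine a modulus of continuity with the polynomial complexity of finite volume eigenvalues, an idea close to the treatment of the density of states by Goldstein and Schlag [10].

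Section 2 fixes the setting. Sections 3 and 4 contain the first two steps of the procedure, and Section 5 contains the induction. The main theorem is proved in Section 6. Two auxiliary lemmas are proved in Section 7.

## 2. Preliminary Remarks

We write $|n|=\max|n_j|$ and $p\wedge p'=p_1p_2'-p_2p_1'$. We may assume $V_0=0$ and $V\not\equiv0$. A vector $n$ with $V_n\ne0$ is called a *harmonic*. For some $c_*,\mu>0$ we require:

1) $|p_n|\ge c_*|n|^{-\mu}$ for all $n\neq0$.

2) For all $n,m$, either $p_n\wedge p_m=0$ or $|p_n\wedge p_m|\ge c_*(|n|+|m|)^{-\mu}$.

3) If $n,m$ are harmonics and $p_n\wedge p_m=0$, then $n$ and $m$ are proportional.

**Remark 2.1.** For the operator of [12], these conditions follow from conditions 3), 4) and 2) of that paper, respectively.

If the wave vectors have algebraic coordinates, take for $\omega_j$ a basis of the group they generate. Then 1) and 2) follow from Liouville's inequality.

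Finally, let $V(x)=V_1(x)+V_2(R_\varphi x)$, where $V_1,V_2$ are $2\pi\mathbb Z^2$-periodic trigonometric polynomials and $R_\varphi$ is a rotation. Then 1)–3) hold whenever $|m_1+m_2\cos\varphi+m_3\sin\varphi|\ge c|m|^{-C}$ for all $m\in\mathbb Z^3\setminus\{0\}$. This is true for almost every $\varphi$.

By $C,c$ we denote positive constants that may depend on $V$. The *complexity* of a semi-algebraic set is the sum of the degrees of the polynomials describing it. In a fixed number of variables, projections, boundaries and cell decompositions have polynomially bounded complexity, and the number of connected components is polynomially bounded as well [1].

**The fiber operator.** Let $E\in\mathbb C$, with $|\operatorname{Im}E|\le1$ and $\operatorname{Re}E$ large. Put $\kappa=\sqrt E$ and $h=1/\kappa$. For $k\in\mathbb C^2$ let
$$\sigma(k)=k_1^2+k_2^2-E,\qquad\sigma_n=\sigma(k+p_n),\qquad (A(k)u)_n=\sigma_nu_n+\sum_mV_mu_{n-m}.$$
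Thus $A(k)=H(k)-E$, where $H(k)$ is the usual fiber operator. The convolution part is again denoted by $V$. Translation by $n$ in $\mathbb Z^l$ conjugates $A(k+p_n)$ to $A(k)$.

From now on $\|\cdot\|$ is the $\ell^1$ norm and $v=\sum|V_m|$. We also use the Hilbert norm $\|u\|_*^2=C_l\sum(1+|n|)^{2l}|u_n|^2$, where $C_l$ is chosen so that $\|u\|\le\|u\|_*$.

**Definition 2.2.** Let $N\ge2$ and $\Lambda\ge1$. The *resonant set* $\mathcal O(N,\Lambda)$ consists of those $k\in\mathbb C^2$ for which
$$\|A(k)u-\delta_0\|_*^2+\Lambda^{-2}\|u\|_*^2>1/16\quad\text{for every }u\text{ supported in }|n|\le N .$$
We put $\mathcal O_\beta(N,\Lambda)=\mathcal O(N,\Lambda)\cap\{|\operatorname{Im}k|\le\beta\}$.

These sets do not depend on the phase $\vartheta$, since a change of phase conjugates $A(k)$ by a diagonal unitary operator.

**Lemma 2.3.**

1. The set $\mathcal O(N,\Lambda)$ decreases as $N$ or $\Lambda$ grows. On it $|\sigma(k)|\le K$, where $K=K(V)$.
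2. If $k\notin\mathcal O(N,\Lambda)$, there is $u$ supported in $|n|\le N$ with $\|u\|\le\Lambda$ and $\|A(k)u-\delta_0\|\le1/4$.
3. If some $u$ supported in $|n|\le N'\le N$ satisfies $\|A(k)u-\delta_0\|+\Lambda^{-1}\|u\|\le c(1+N')^{-l}$, then $k\notin\mathcal O(N,\Lambda)$.
4. The set $\mathcal O(N,\Lambda)$ is given by one polynomial inequality of degree at most $CN^l$ in $\operatorname{Re}k$, $\operatorname{Im}k$.

*Proof.* For part 1 try $u=\delta_0/\sigma$. Parts 2 and 3 follow by comparing the two norms. For part 4, the minimum over $u$ in Definition 2.2 is a ratio of two Gram determinants, with a positive denominator. ∎

**Thin sets.** Diameters in the $k$-space are measured in the metric
$$\operatorname{dist}(k,k')=|k-k'|+|\sigma(k)-\sigma(k')| .$$
Since $\sigma_n=\sigma+2\langle k,p_n\rangle+|p_n|^2$, with the bilinear pairing, we have
$$\operatorname{dist}(k+p_n,k'+p_n)\le C(1+|n|)\operatorname{dist}(k,k').\tag{2.1}$$

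Let $D=D(l,\mu)$ be the integer from Lemma 5.1. An *algebraic arc* is a continuous path in the zero set of a nonzero polynomial of degree at most $D$ on $\mathbb C^2$. A set is *$\varepsilon$-thin* if it contains no algebraic arc of diameter $\ge\varepsilon$.

Lemma 2.3(4) has the following consequence.

**(T)** Suppose that the part of $\mathcal O(N,\Lambda)$ cut out by boundedly many inequalities of bounded degree is $\varepsilon$-thin. Then its intersection with any curve of degree at most $D$ is a union of at most $N^C$ sets of diameter at most $\varepsilon$.

**Local coordinates.** Given a unit vector $\nu\in\mathbb R^2$, rotate the axes so that $\nu=(1,0)$. Define $q$ and $z$ by
$$k_1+ik_2=\kappa+iq,\qquad z=hq .$$
Then $k_1-ik_2=(\kappa+h\sigma)/(1+iz)$, and therefore
$$2hk_1=1+iz+\frac{1+h^2\sigma}{1+iz},\qquad k_2=q\,\frac{2+iz}{2+2iz}-\frac{h\sigma}{2i(1+iz)} .\tag{2.2}$$

In the region $|z|\le1/2$, $|\sigma|\le K+1$, the functions $(q,\sigma)$ are holomorphic coordinates, and $\operatorname{dist}\asymp|q-q'|+|\sigma-\sigma'|$. A curve of degree $D$ becomes a curve of degree at most $2D$ in these coordinates.

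If $|\operatorname{Im}k|\le2$ and $|\sigma|\le K$, then $|\operatorname{Re}k|=|\kappa|+O(1)$. In this case $|z|$ is at most the angle between $\operatorname{Re}k$ and $\nu$, plus $O(|h|)$.

Throughout, $N_0=\lceil\log^2|\kappa|\rceil$ and $s_0=\exp(-(\log|\kappa|)^{1/3})$.

## 3. Step I

### 3.1. Perturbation Formulas

Fix $\nu$ and write $p_n=(a_n,b_n)$. A site $n$ is *tangential* if $a_n=0$. We call $\nu$ a *Bragg direction* if some harmonic is tangential. Put $y=1/q$, so that $h=zy$, and let
$$\theta=y\ \text{ if }\nu\text{ is a Bragg direction},\qquad\theta=h\ \text{ otherwise}.$$

Let $n\ne0$. By (2.2), the following holds.

- If $n$ is not tangential, $h\sigma_n$ is holomorphic in $(z,y,\sigma)$ and equals $2a_n\ne0$ at $z=y=0$.
- If $n$ is tangential, $y\sigma_n$ is holomorphic and equals $2b_n\neq0$ at $z=y=0$. Moreover, $\sigma_n=\sigma+2b_nq+b_n^2$ at $z=0$.

Let $G_0$ be the diagonal operator with entries $-1/\sigma_n$ for $n\ne0$ and $0$ for $n=0$. Put
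$$\psi_P=\sum_{j=0}^P(G_0V)^j\delta_0,\qquad\Sigma_P=-(V\psi_P)_0 .$$
Then
$$A(k)\psi_P=(\sigma-\Sigma_P)\delta_0+r_P,\tag{3.1}$$
where $r_P$ is the restriction of $V(G_0V)^P\delta_0$ to $n\ne0$.

The function $\Sigma_P$ is a sum over closed paths from $0$ with $j\le P$ intermediate sites. If $\nu$ is not a Bragg direction, two consecutive sites of a path cannot both be tangential. So in all cases the term of such a path is divisible by $\theta^{\lceil j/2\rceil}$.

Hence $\Sigma_P$ converges to a formal series $\Sigma\in\theta\,\mathbb C[[z,y,\sigma]]$. The equation $\sigma=\Sigma$ has a unique solution $g\in\theta\,\mathbb C[[z,y]]$. This is the formal isoenergetic curve.

Let $g_P$ be the $P$-th iterate of the map $\sigma\mapsto\Sigma_P$, started at $\sigma=0$. It is a convergent series in $(z,y)$, and $g-g_P$ is divisible by $\theta^{\lfloor P/2\rfloor}$. For fixed $h$ it is a rational function of $q$, whose degree is bounded in terms of $P$.

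Differentiation at fixed $h$ is given by
$$\mathcal D=q\partial_q=z\partial_z-y\partial_y .$$
Let $w$ be the Wronskian, with respect to $\mathcal D$, of the $m=(2D+1)^2$ series $y^\alpha g^\beta$, $0\le\alpha,\beta\le2D$. Define $w_P$ in the same way from $g_P$.

**Lemma 3.1.** For every $\nu$ there are integers $a,I$ with the following property. For each $P\ge2a+2$ there is $r_1>0$ such that
$$\max_{i\le I}|\mathcal D^iw_P|\ge r_1|\theta|^a\qquad\text{when }|z|,|y|\le r_1 .\tag{3.2}$$

*Proof.* First we show that $w\neq0$. If $\nu$ is a Bragg direction, $g(0,y)$ is not algebraic over $\mathbb C(y)$, by Lemma 7.1. So the series $y^\alpha g(0,y)^\beta$ are linearly independent, and $w(0,y)\ne0$.

For general $\nu$ put $t=1+iz=h(k_1+ik_2)$. Each $1/\sigma_n$ lies in $h\,\mathbb C(t)[[h,\sigma]]$. Therefore $g$ is the expansion at $t=1$ of the unique solution of $\sigma=\Sigma$ in $h\,\mathbb C(t)[[h]]$. A change of $\nu$ only multiplies $t$ by a constant. Now $w=0$ if and only if the elements $t^\alpha g^\beta$, $0\le\alpha,\beta\le2D$, are linearly dependent over $\mathbb C((h))$. This property does not depend on $\nu$, and a Bragg direction exists. Hence $w\ne0$ for every $\nu$.

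Let $\mathfrak J\subset\mathbb C[[z,y]]$ be the ideal generated by all $\mathcal D^iw$. It is generated by those with $i\le I$, for some $I$, and it is closed in the adic topology. The operator $\mathcal D$ multiplies $z^iy^j$ by $i-j$. So $\mathfrak J$ contains the component of $w$ in each eigenspace of $\mathcal D$. Such a component is a power of $z$ or of $y$ times a series in $h=zy$. If it is nonzero, it is a monomial times a unit. Hence $h^{a'}\in\mathfrak J$ for some $a'$.

In a Bragg direction we also have $w=y^pw_0(y)+zw_1$ with $w_0(0)\ne0$. Thus, modulo $\mathfrak J$,
$$y^{a'}(y^pw_0)^{a'}\equiv h^{a'}(-w_1)^{a'}\equiv0 .$$
So in both cases $\theta^a=\sum_{i\le I}c_i\mathcal D^iw$ for some $a$ and some formal series $c_i$.

If $P\ge2a+2$, each $\mathcal D^i(w-w_P)$ is divisible by $\theta^{a+1}$. Then $\sum c_i\mathcal D^iw_P$ is $\theta^a$ times a unit. For convergent series, ideal membership is the same in the formal ring and in the convergent ring. This gives (3.2). ∎

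### 3.2. Algebraic Arcs outside the Diffraction Zones

The next lemma and its proof are valid for any fixed degree $D$ and for all complex $\kappa$.

**Lemma 3.2.** For every $\nu$ there are $P$ and $c_0,r\in(0,1/10]$ such that, for $0<\tau\le r$, the set
$$\mathcal O(PQ,\tau^{-P})\cap\{|z|\le r,\ \tau/2\le|\theta|\le2\tau\}$$
is $\tau^{c_0}$-thin.

*Proof.* Choose $P$ so that $2P/5\ge a+m+I+2$. Constants in this proof may depend on $P$, and $r$ is chosen last. Suppose that the set contains an algebraic arc $\gamma$ of diameter $s=\tau^{c_0}$.

Use (3.1) with $\psi_1$, and apply Lemma 2.3(3) to $u=\psi_1/(\sigma-\Sigma_1)$. This gives $|\sigma|\le C\tau$ on $\gamma$. So the $q$-projection of $\gamma$ has diameter at least $s/C$. We pass to a subarc whose projection $\Gamma$ has diameter at least $s/C$, and stays at distance $s/C$ from the finitely many points $-b_n/2$ with $n$ tangential, $|n|\le PQ$. The point $0$ is one of these.

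Let $q\in\Gamma$, $|\sigma|\le\tau^{1/2}$ and $0<|n|\le PQ$. Then $|\sigma_n|\ge1/(C\tau)$, unless $n$ is tangential and $\nu$ is not a Bragg direction. In that case $|\sigma_n|\ge s/C$. Counting the non-tangential sites of each path, we obtain
$$\|\psi_P\|\le2,\qquad|\Sigma_P|\le C\tau,\qquad\|r_P\|\le C\tau^{2P/5}.$$
By (3.1) and Lemma 2.3(3), $|\sigma-\Sigma_P|\le C\tau^{2P/5}$ on the arc. Cauchy's estimate gives $|\partial_\sigma\Sigma_P|\le C\tau^{1/2}$ for $|\sigma|\le\tau^{1/2}/2$. Therefore
$$|\sigma-g_P(q)|\le C\tau^{2P/5}\quad\text{on the arc}.$$

The arc lies on a curve $R(y,\sigma)=0$. Here $R$ has degree at most $2D$ in each variable, and its largest coefficient is $1$. Put $G(q)=R(y,g_P(q))$. This is a rational function of degree at most $d_P$, and $|G|\le Cs^{-2D}\tau^{2P/5}$ on $\Gamma$.

Choose $q_1$ within a bounded distance of $\Gamma$, with $|q_1|\ge1/r_1$, at distance at least $2$ from the poles of $G$. The continuum $\Gamma$ has capacity at least $s/C$. Applying the Bernstein–Walsh inequality to the numerator of $G$, we get
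$$|G(q)|\le Cs^{-2D-d_P}\tau^{2P/5}\qquad\text{for }|q-q_1|\le1 .$$

At $q_1$ we have $|z|,|y|\le r_1$, $|\theta|\asymp\tau$ and $|q_1|\le C/\tau$. The Wronskian $w_P$ does not change if the monomial with coefficient $1$ in $R$ is replaced by $G$. The other monomials and their $\mathcal D$-derivatives are bounded. So Cauchy's estimates give
$$\max_{i\le I}|\mathcal D^iw_P(q_1)|\le Cs^{-2D-d_P}\tau^{2P/5-m-I}.$$
Choose $c_0$ with $c_0(2D+d_P)\le1$. The right-hand side is then at most $C\tau^{a+1}$, which contradicts (3.2) for small $r$. ∎

### 3.3. Diffraction Zones

Let $\nu$ be a Bragg direction. By condition 3), the tangential harmonics are multiples of one vector $n_*$, with $p_{n_*}=(0,b)$ and $b>0$. They form a nonconstant periodic potential
$$U(x_2)=\sum_jV_{jn_*}e^{ijbx_2}.$$
Let $B(\xi,e)$ be the operator on $\mathbb Z$ given by the diagonal $(\xi+jb)^2-e$ plus convolution with $V_{jn_*}$. The restriction of $A(k)$ to $\mathbb Zn_*$ is $B(\xi,e)$, where
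$$\xi=k_2,\qquad e=E-k_1^2=\xi^2-\sigma .$$

Let $\Delta_U$ be the Hill discriminant of $U$, and put
$$f(\xi,e)=\Delta_U(e)-2\cos(2\pi\xi/b).$$
The operator $B(\xi,e)$ fails to be invertible exactly when $f=0$. If $\operatorname{Im}\xi$ and $\operatorname{Im}\sqrt e$ are bounded, then variation of constants over one period gives
$$|f|\le C,\qquad\|B(\xi,e)^{-1}\|_{\ell^2\to\ell^2}\le C(2+|e|)^C/|f| .\tag{3.3}$$

**Lemma 3.3.** There is $C_1$ with the following property for large $|\kappa|$. If $T\ge N_0$ and $\exp(C_1\log^2T)\le\Lambda\le|\kappa|^{1/2}$, then the set $\mathcal O_2(N_0,\Lambda)\cap\{|k_2|\le T\}$ is $T^{-1}$-thin.

*Proof.* (i) We first show that $|f|\le T^C/\Lambda$ on this set.

Let $\psi=B^{-1}\delta_0$. Consider the set consisting of $j=0$ and those $j$ with $|(\xi+jb)^2-e|\le2v$. It has boundedly many elements. Outside it, $|\psi_j|\le\frac12\max_{|i-j|\le Q}|\psi_i|$. Choose $J$ with $N_0/C\le J\le N_0/(2|n_*|)$ so that $\pm J$ are at distance at least $N_0/C$ from this set. Cut $\psi$ off at $|j|=J$, and regard the result $\tilde\psi$ as a vector on $\mathbb Zn_*$. The cutoff error is at most $C2^{-N_0/C}\|\psi\|_{\ell^2}$.

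Let $V'$ be the non-tangential part of $V$. On the support of $V'\tilde\psi$ we have $|\sigma_n|\ge|\kappa|/C$. By (3.3), the vector $u=\tilde\psi+G_0V'\tilde\psi$ satisfies
$$\|u\|\le T^C/|f|,\qquad\|A(k)u-\delta_0\|\le T^C|h|/|f| .$$
The claim follows from Lemma 2.3(3).

(ii) Let $|\operatorname{Im}\xi_0|\le2$ and $|e_0-\xi_0^2|\le K$. Rescale the polydisc
$$\Pi=\{|\xi-\xi_0|<1,\ |e-e_0|<1+|\xi_0|\}$$
to the unit polydisc, and fix $c>0$. We claim that
$$\max_{\gamma'}|f|\ge(2+|\xi_0|)^{-C}\tag{3.4}$$
for every arc $\gamma'\subset\Pi$ of rescaled diameter at least $c$ that lies on a curve of degree at most $2D$ in the $(\xi,e)$-plane.

For bounded $\xi_0$ this follows by compactness. Otherwise a limit of such arcs would be a nondegenerate continuum in an algebraic curve, on which $f=0$. Then $f$ would vanish on a component of that curve, contrary to Lemma 7.1.

Now let $\tau=1/|\xi_0|$ be small, and suppose $|f|\le\eta$ on $\gamma'$. Take $(\xi,e)\in\gamma'$. There is $\xi'$ with $f(\xi',e)=0$ and $|\xi'-\xi|\le C\eta^{1/2}$. Let $\chi\in\ell^2$ be a nonzero vector annihilating the range of $B(\xi',e)$, and let $|\chi_j|$ be maximal. Then $|(\xi'+jb)^2-e|\le v$. So only boundedly many $j$ occur, and $|\xi+jb|=|\xi_0|+O(1)$.

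Pairing with $\chi$ shows that $\|B(\xi'+jb,e)u-\delta_0\|\ge1$ for all finitely supported $u$. Take $P,c_0$ from Lemma 3.2, applied to the potential $U$ (with $l=1$) and the degree $4D$. If $\eta\le\tau^{2P+4}$, Lemma 2.3(2) shows that $(\xi+jb,e)$ is $(PQ,\tau^{-P})$-resonant for $U$.

Resonance for $U$ depends only on $(k_2,e)$, so we may use Lemma 3.2 with an arbitrarily large auxiliary value of $\kappa$. By (T), the arc $\gamma'$ is covered by boundedly many sets, on each of which $\xi$ varies by $O(\tau^{c_0})$ and $e=(\xi+jb)^2+O(1)$. Their rescaled diameters are $O(\tau^{c_0})$. This is impossible for small $\tau$, and (3.4) is proved.

(iii) Suppose that the set in the lemma contains an algebraic arc of diameter $1/T$. Its image in the $(\xi,e)$-plane lies on a curve of degree at most $2D$. In the polydisc $\Pi$ centered at its initial point, the image has rescaled diameter at least $T^{-3}$.

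Apply Lemma 7.2 to $\log|f|-C$, using (i). We obtain an arc $\gamma'$ as in (ii) on which
$$\log|f|\le C-c\log\Lambda/\log T .$$
For large $C_1$ this contradicts (3.4). ∎

### 3.4. The First Resonant Set

**Theorem 3.4.** There is $P$ such that $\mathcal O_2(N_0,|\kappa|^P)$ is $s_0$-thin for all large $|\kappa|$.

*Proof.* Cover the unit circle by finitely many of the arcs of angular radius $r(\nu)/2$ about directions $\nu$, with $r(\nu)$ from Lemma 3.2. Let $P$ be the largest of the corresponding exponents. An algebraic arc of diameter $s_0$ in the resonant set lies in $\{|z|\le r(\nu)\}$ for one of these $\nu$. There are three cases.

- If $\nu$ is not a Bragg direction, Lemma 3.2 with $\tau=|h|$ gives a contradiction.
- If $\nu$ is a Bragg direction and $|q|\ge s_0^{-1/c_0}$ at some point of the arc, use Lemma 3.2 with $\tau=1/|q|\ge|h|$.
- Otherwise $|k_2|\le T=2s_0^{-1/c_0}$ on the arc. Since $\log^2T=O((\log|\kappa|)^{2/3})$, Lemma 3.3 applies with $\Lambda=|\kappa|^{1/2}$. ∎

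## 4. Step II

### 4.1. Preparation for Step II. Analytic Part

The following proposition is also used at all later steps. Write
$$\mathcal O^{(L)}=\mathcal O_{1+1/L}(L,e^L).$$

**Proposition 4.1.** There is $C_2$ with the following property for large $|\kappa|$. Let $M=L^{1/10}\ge\log|\kappa|$, $N,N'\le M$ and $\Lambda,\Lambda'\le e^M$. Assume that:

(a) for every $k_0\in\mathcal O^{(L)}$, the set $S=\{|n|\le L:\ k_0+p_n\in\mathcal O(N,\Lambda)\}$ has at most $M$ elements;

(b) the set $\mathcal O_{1+2/L}(N',\Lambda')$ is $\varepsilon$-thin, where $\varepsilon\le L^{-C_2}\Lambda^{-1}$.

Then $\mathcal O^{(L)}$ is $e^{-\sqrt L}$-thin.

*Proof.* Suppose that $\gamma\subset\mathcal O^{(L)}$ is an algebraic arc of diameter $e^{-\sqrt L}$, starting at $k_0$. Take $\nu$ along $\operatorname{Re}k_0$. Let $\Pi$ be the polydisc of radius $\rho=L^{-2}\Lambda^{-1}$ about $k_0$ in the coordinates $(q,\sigma)$. Then $\gamma\subset\Pi$, and $|\operatorname{Im}k|\le1+2/L$ on $\Pi$.

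*Reduction to the resonant sites.* By (a), there is $L'\in[L/4,L/2]$ such that no site of $S$ satisfies $L'-L/(10M)\le|n|\le L'$. Put $\Omega=\{|n|\le L'\}$, $S'=S\cap\Omega$ and $J=\#S'$.

For $n\in\Omega\setminus S$, apply Lemma 2.3(2) at $k_0+p_n$. We get a vector $u^{(n)}$, supported within distance $M$ of $n$, with $\|u^{(n)}\|\le\Lambda$. By (2.1),
$$\|A(k)u^{(n)}-\delta_n\|\le1/4+CL\rho\Lambda\le1/2\qquad\text{for all }k\in\Pi .$$

Let $\mathcal U\delta_n=u^{(n)}$ for these $n$, and $\mathcal U\delta_n=0$ for all other $n$. Then
$$A(k)\mathcal U=\chi_{\Omega\setminus S}+R(k),\qquad\|R(k)\|\le1/2,$$
where $\chi$ denotes multiplication by a characteristic function. The operator $R(k)$ is holomorphic in $k$, enlarges supports by at most $2M$, and annihilates $\delta_s$ for $s\in S'$.

Put $\pi(k)=\chi_{S'}(I+R(k))^{-1}$. Then $\|\pi\|\le2$ and $\pi\delta_s=\delta_s$ for $s\in S'$. Every $\mathbf f\in\ell^1$ satisfies
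$$\mathbf f=A\,\mathcal U(I+R)^{-1}\mathbf f+\pi\mathbf f+\chi_{\Omega^c}(I+R)^{-1}\mathbf f .\tag{4.1}$$

*A plurisubharmonic function.* Consider all families $W=(W_s)_{s\in S'}$, where $W_s$ is supported within distance $M$ of $s$ and $\|W_s\|\le e^M$. Let $\Phi_W(k)$ be the $J\times J$ matrix with columns $\pi(k)A(k)W_s$. Each column has norm at most $e^{4M}$. So
$$\phi(k)=\max_W\log|\det\Phi_W(k)|-4MJ$$
is continuous, plurisubharmonic and nonpositive on $\Pi$. If $J=0$, we put $\phi=0$. This function has two properties.

First,
$$\phi(k)\ge-5M^2\quad\text{if }k+p_s\notin\mathcal O(N',\Lambda')\text{ for all }s\in S'.\tag{4.2}$$
Indeed, Lemma 2.3(2) provides $W_s$ with $\|A(k)W_s-\delta_s\|\le1/4$. Then $\|\Phi_W(k)-I\|\le1/2$, and so $|\det\Phi_W(k)|\ge2^{-J}$.

Second,
$$k\notin\mathcal O(L,e^L)\quad\text{if }\phi(k)\ge-L^{3/4}.\tag{4.3}$$
Indeed, by Cramer's rule $\|\Phi_W(k)^{-1}\|\le Me^{L^{3/4}}$ for some $W$. Solve $\Phi_W(k)\mathbf c=\pi\delta_0$, and put
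$$u'=\sum_sc_sW_s,\qquad\mathbf f=\delta_0-Au',\qquad u=u'+\mathcal U(I+R)^{-1}\mathbf f .$$
Then $\pi\mathbf f=0$, the vector $u$ is supported in $|n|\le L$, and $\|u\|,\|\mathbf f\|\le e^{2L^{3/4}}$. The support of $\mathbf f$ is at distance at least $L/(20M)$ from $\Omega^c$. By (4.1) and the Neumann series,
$$\|Au-\delta_0\|=\|\chi_{\Omega^c}(I+R)^{-1}\mathbf f\|\le2^{1-L/(40M^2)}e^{2L^{3/4}}.$$
Since $L/M^2=L^{4/5}$, Lemma 2.3(3) gives (4.3).

*Conclusion.* By (4.3), $\phi\le-L^{3/4}$ on $\gamma$. Lemma 7.2 yields an arc $\gamma'\subset\Pi$ of the same curve, of diameter at least $c\rho$, on which
$$\phi\le-cL^{1/4}<-5M^2 .$$
By (4.2), $\gamma'$ is covered by the sets $\mathcal O_{1+2/L}(N',\Lambda')-p_s$, $s\in S'$. By (b), (T) and (2.1), it is then covered by at most $M^C$ sets of diameter at most $CL\varepsilon$. For large $C_2$ the sum of these diameters is less than $c\rho$. This is impossible, because $\gamma'$ is connected. ∎

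### 4.2. Preparation for Step II. Geometric Part

Put $\Lambda_0=s_0^{-1/2}$.

**Lemma 4.2.** Fix $A_1$. Let $|\kappa|$ be large, $N_0\le L\le N_0^{A_1}$, $|\operatorname{Im}k_0|\le2$ and $|\sigma(k_0)|\le K$. Then the set
$$S=\{|n|\le L:\ k_0+p_n\in\mathcal O(N_0,\Lambda_0)\}$$
has at most $N_0^{C}$ elements, where $C$ does not depend on $A_1$.

*Proof.* Let $x=\operatorname{Re}k_0$, so that $|x|\asymp|\kappa|$. For $n\in S$ we have $|\sigma_n|\le K$, and hence $|\langle k_0,p_n\rangle|\le CL^2$. We use the elementary inequality
$$|x|\,|p\wedge p'|\le|\langle x,p\rangle|\,|p'|+|\langle x,p'\rangle|\,|p| .\tag{4.4}$$
Together with condition 2), it shows that all $p_n$, $n\in S$, are parallel. We may assume that $S$ contains some $n\ne0$. Take $\nu\perp p_n$.

Suppose that $\nu$ is not a Bragg direction. By (4.4) and condition 2), $|\langle x,p_m\rangle|\ge|\kappa|L^{-C}$ for every harmonic $m$. So $|\sigma_{n+m}|\ge|\kappa|L^{-C}$ for all $n\in S$. Using (3.1) with $\psi_1$ at $k_0+p_n$, we get $|\sigma_n|\le C/\Lambda_0$. Now $\sigma_n$ is a monic quadratic polynomial in $b_n$. So $b_n$ lies within $C\Lambda_0^{-1/2}$ of one of its two roots. By condition 1), $\#S\le2$.

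Suppose that $\nu$ is a Bragg direction. By condition 1), all points $k_0+p_n$, $n\in S$, lie in $\{|k_2|\le T\}$ with $T=L^C$. We take $C$ so large that the distances between these points exceed $1/T$. Since $\log^2T=o(\log\Lambda_0)$, Lemma 3.3 applies with $\Lambda=\Lambda_0$. The points lie on one line. By (T), they are covered by $N_0^C$ sets of diameter at most $1/T$, each containing at most one of them. ∎

### 4.3. The Second Resonant Set

**Theorem 4.3.** There is $A_0$ with the following property. For every $A_1$ and all large $|\kappa|$, the set $\mathcal O^{(L)}$ is $e^{-\sqrt L}$-thin when $N_0^{A_0}\le L\le N_0^{A_1}$.

*Proof.* Apply Proposition 4.1 with
$$(N,\Lambda)=(N_0,\Lambda_0),\qquad(N',\Lambda')=(N_0,|\kappa|^P),\qquad\varepsilon=s_0 .$$
For large $A_0$, hypothesis (a) is Lemma 4.2. Hypothesis (b) is Theorem 3.4, because $s_0^{1/2}\le L^{-C_2}$. ∎

## 5. Induction

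### 5.1. Properties of the Quasi-periodic Lattice

The next lemma is a version of the Pila–Wilkie theorem [16] with polynomial dependence on the degree.

We use the Yomdin–Gromov lemma in the form proved by Binyamini and Novikov [2, Theorem 1]. It states that a semi-algebraic subset of $[0,1]^j$, of dimension $j'$ and complexity $\beta$, is covered by the images of at most $\operatorname{poly}_j(\beta)\,r^{j'}$ maps $\varphi$ defined on $(0,1)^{j'}$, with $|\partial^\alpha\varphi|\le\alpha!$ for $|\alpha|\le r$.

**Lemma 5.1.** There are $D$ and $C_3$, depending only on $l$ and $\mu$, with the following property for large $L$. Let $\mathcal B\subset\mathbb R^2$ be given by one polynomial inequality of degree at most $d$, where $d\ge2$. Suppose that $\mathcal B$ contains no arc of Euclidean diameter $\ge L^{-C_3}$ of an algebraic curve of degree at most $D$. Then
$$\#\{|n|\le L:\ p_n\in\mathcal B\}\le d^{C_3}L^{1/20}.$$

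*Proof.* We prove the following statement by induction on $j$.

$(*_j)$ *For all $\beta,\eta>0$ there are $D,C_3$ with the following property, for large $L$ and $\mathcal B$ as in the lemma. Let $G:Y\to\mathbb R^2$ be a semi-algebraic map of complexity at most $\beta$, where $Y\subset[-L,L]^j$. Let $\Xi\subset Y\cap\mathbb Z^j$. Suppose that $G(\Xi)\subset\mathcal B$ and that the images of distinct points of $\Xi$ are at least $L^{-\mu-1}$ apart. Then $\#\Xi\le d^{C_3}L^\eta$.*

By condition 1), the lemma is $(*_l)$ for $G(n)=p_n$. The case $j=0$ is trivial. Let $j\ge1$.

An algebraic hypersurface of bounded degree splits into boundedly many cells of bounded complexity, each projecting injectively onto $j-1$ of the coordinates. So, by $(*_{j-1})$, such a hypersurface contains at most $d^CL^{\eta/3}$ points of $\Xi$. It remains to cover $\Xi$ by $d^CL^{\eta/2}$ hypersurfaces of bounded degree.

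Decompose $Y$ into boundedly many cells of bounded complexity. The cells that are not open lie in hypersurfaces of bounded degree. We arrange that on each open cell $Y'$ the map $G$ is $C^1$ and one of two alternatives holds:

- all first partial derivatives of $G$ are at most $L^{-\mu-3}$ in modulus;
- one fixed partial derivative of one component of $G$ is larger than $L^{-\mu-3}$ in modulus.

Any two points of $Y'$ are joined in $Y'$ by a path of length at most $CL$ [20, Chapter 4]. So in the first case $Y'$ contains at most one point of $\Xi$.

In the second case, start at a point of $\Xi\cap Y'$ and move in the distinguished coordinate direction. We must leave $Y'\cap G^{-1}(\mathcal B)$ within distance $\delta=L^{\mu+3-C_3}$. Otherwise the image of the segment would be an arc in $\mathcal B$, of diameter at least $L^{-C_3}$, on a curve of degree bounded in terms of $\beta$. We take $D$ above this bound.

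Thus $\Xi\cap Y'$ lies within distance $\delta$ of the boundary $Z$ of $Y'\cap G^{-1}(\mathcal B)$. The set $Z$ has dimension less than $j$ and complexity at most $d^C$. If $j=1$, it consists of at most $d^C$ points, and we are done.

Let $j\ge2$. Parametrize $Z/L$ by $d^C$ maps $\varphi$ on $(0,1)^{j-1}$ with bounded $C^r$ norms. Divide their domains into cubes of side $\varrho=L^{-\eta/(3j)}$.

Let $p=\binom{b+j}{j}$ be the number of monomials $x^\alpha$ of degree at most $b$ in $j$ variables. Take integer points $x^{(1)},\dots,x^{(p)}$ within distance $\delta$ of the image of one cube under $L\varphi$. The determinant $\det[(x^{(i)}/L)^\alpha]$ is either zero or at least $L^{-bp}$ in modulus.

Replace the points $x^{(i)}/L$ by nearby points in the image of the cube, and expand by Taylor's formula. There are only $O(i^{j-1})$ monomials of order less than $i$ in $j-1$ variables. So, for $r$ large in terms of $b$, the modulus of the determinant is at most
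$$C\delta+C\varrho^{\,cp^{1+1/(j-1)}},\qquad c=c(j)>0,$$
as in [3], [16]. We have $p^{1/(j-1)}/b\to\infty$ as $b\to\infty$. Choose $b$ large, and then $C_3$ large, so that this bound is less than $L^{-bp}$.

All these determinants then vanish. Hence the integer points attached to one cube lie on one hypersurface of degree at most $b$. There are at most $d^CL^{\eta/3}$ cubes, which proves $(*_j)$. ∎

### 5.2. The Resonant Sets at All Scales

**Theorem 5.2.** There is $\lambda_*$ such that, for $\operatorname{Re}E\ge\lambda_*$ and $|\operatorname{Im}E|\le1$, the set $\mathcal O^{(L)}$ is $e^{-\sqrt L}$-thin for every integer $L\ge N_0^{A_0}$.

*Proof.* Fix a large constant $A$, depending on $l$ and $C_3$. Theorem 4.3 with $A_1=AA_0$ covers the range $L\le N_0^{A_1}$.

Let $L>N_0^{A_1}$, and assume the statement for smaller scales. Put $N=\lceil L^{1/A}\rceil$ and $N'=N^3$. Both lie in $[N_0^{A_0},L^{1/10}]$. We apply Proposition 4.1 with $\Lambda=e^N$ and $\Lambda'=e^{N'}$.

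Let $k_0\in\mathcal O^{(L)}$. By the statement at scale $N$, the set
$$\mathcal B=\{x\in\mathbb R^2:\ k_0+x\in\mathcal O(N,e^N)\}$$
contains no algebraic arc of Euclidean diameter $e^{-\sqrt N}$. Since $e^{-\sqrt N}\le L^{-C_3}$, Lemma 5.1 gives
$$\#S\le(CN^l)^{C_3}L^{1/20}\le L^{1/10}.$$
This is hypothesis (a). Hypothesis (b) is the statement at scale $N'$, since $e^{-N^{3/2}}\le L^{-C_2}e^{-N}$. ∎

By (T), we obtain the following.

**Corollary 5.3.** For $E$ as in Theorem 5.2 and $N\ge N_0^{A_0}$, the set $\mathcal O(N,e^N)$ meets every line in $\mathbb R^2$ in a set of length at most $N^Ce^{-\sqrt N}$.

## 6. Proof of Absolute Continuity of the Spectrum

### 6.1. Finite Volume Approximations

Fix a compact interval $\mathcal I\subset(\lambda_*,\infty)$ and a bounded rectangle $\mathcal R=\mathcal R_1\times\mathcal R_2\subset\mathbb R^2$. Constants may now depend on both. Let $F\in L_2(\mathbb R^2)$ have Fourier transform $\mathbf 1_{\mathcal R}$, and let $\mathsf m$ be its spectral measure.

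For real $k$, let $H_L(k)$ be the restriction of $H(k)$ to $|n|\le L$. Put $\chi_k(n)=\mathbf 1_{\mathcal R}(k+p_n)$. Define complex measures on $\mathbb R$ by
$$\mathsf m_{L,k_2}(\mathcal J)=\int_{\mathcal R_1}\sum_{|n|\le L}\chi_k(n)\big(\mathbf 1_{\mathcal J}(H_L(k))\delta_0\big)_n\,dk_1,\qquad\mathsf m_L=\int_{\mathcal R_2}\mathsf m_{L,k_2}\,dk_2 .$$
Their total variations are at most $L^C$.

Expand $e^{-itH}$ and $e^{-itH_L(k)}$ in Dyson series in $V$. The Fourier transforms of $\mathsf m$ and $\mathsf m_L$ have the same terms up to order $L/Q$. So they differ by at most
$$C\sum_{j>L/Q}(v|t|)^j/j!,$$
which is at most $e^{-cL}$ for $|t|\le cL$. It follows that
$$\int\varphi\,d\mathsf m_L\to\int\varphi\,d\mathsf m\qquad\text{for every }\varphi\in C_0^\infty(\mathbb R).\tag{6.1}$$

**Lemma 6.1.** Let $C\le N\le L^{1/4}$, $\operatorname{Re}E\in\mathcal I$, $|\operatorname{Im}E|\le1$ and $k_2\in\mathbb R$. For all real $k_1$ outside a set of measure $L^Ce^{-\sqrt N}$, there is $u$ supported in $|n|\le L-Q$ with
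$$\|u\|\le2e^N,\qquad\|(H(k)-E)u-\delta_0\|\le e^{-\sqrt L}.$$

*Proof.* By Corollary 5.3, outside such a set no point $k+p_n$ with $|n|\le L$ belongs to $\mathcal O(N,e^N)$. Define $\mathcal U$ and $R$ as in Proposition 4.1, with $\Omega=\{|n|\le L\}$ and $S=\emptyset$. Now $\|R\|\le1/4$, and $R$ enlarges supports by at most $2N$. Take
$$u=\mathcal U\sum_{0\le j<L/(4N)}(-R)^j\delta_0 .\qquad∎$$

### 6.2. Convergence in Total Variation

**Lemma 6.2.** For large $L$, the measure $\mathsf m_{L,k_2}$ is absolutely continuous. The total variation of $\mathsf m_{L,k_2}-\mathsf m_{2L,k_2}$ on $\mathcal I$ is at most $1/L$, uniformly in $k_2$.

*Proof.* Below $L'$ is either $L$ or $2L$. For the vector $u$ of Lemma 6.1, we have $H_{L'}(k)u=H(k)u$.

*Concentration.* Let $e\in\mathcal I$, $\eta=e^{-2N}$ and $\zeta_e(\lambda)=\min(1,\eta/|\lambda-e|)$. Apply Lemma 6.1 at the energy $e$. Outside the exceptional set,
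$$\|\zeta_e(H_{L'})\delta_0\|_{\ell^2}\le\eta\|u\|+e^{-\sqrt L}.$$
Hence
$$\int_{\mathcal R_1}\|\zeta_e(H_{L'}(k))\delta_0\|_{\ell^2}\,dk_1\le L^Ce^{-\sqrt N},\qquad C\le N\le L^{1/4}.\tag{6.2}$$

*Comparison on intervals.* Let $N=\lfloor L^{1/4}\rfloor$, and let $\mathcal J\subset\mathcal I$ be an interval with endpoints $e_1,e_2$. Take the boundary of the rectangle with vertices $e_1\pm i$, $e_2\pm i$, and remove the part where $|\operatorname{Im}E|<\eta$. The integral of $(2\pi i)^{-1}(E-\lambda)^{-1}$ over this contour differs from $\mathbf 1_{\mathcal J}(\lambda)$ by at most $C(\zeta_{e_1}+\zeta_{e_2})(\lambda)$.

Fix $E$ on the contour. For $k_1$ outside the exceptional set, both vectors $(H_{L'}-E)^{-1}\delta_0$ are within $e^{-\sqrt L}/|\operatorname{Im}E|$ of $u$ in $\ell^2$. On the exceptional set their norms are at most $1/|\operatorname{Im}E|$. The integral of $1/|\operatorname{Im}E|$ over the contour is $O(N)$. Together with (6.2), this gives
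$$|\mathsf m_{L,k_2}(\mathcal J)-\mathsf m_{2L,k_2}(\mathcal J)|\le L^Ce^{-\sqrt N}.\tag{6.3}$$

*Structure of the densities.* Let $\lambda_j(k_1)$ be the distinct eigenvalues of $H_{L'}(k)$, with spectral projections $\mathcal E_j$. Put
$$c_j(k_1)=\sum_n\chi_k(n)(\mathcal E_j\delta_0)_n .$$
Split $\mathcal R_1$ into $L^C$ intervals on which $\chi_k(n)$ is constant for all $|n|\le L'$. On each of them, the $\lambda_j$ are the zeros in $\lambda$ of the polynomial $\det(H_{L'}(k)-\lambda)$, and the $-c_j$ are residues of a rational function of $(k_1,\lambda)$. All degrees are at most $L^C$. So $\lambda_j$ and $c_j$ are semi-algebraic functions of complexity at most $L^C$.

The determinant is monic in $k_1$. Hence no $\lambda_j$ is constant on an interval. After a further splitting into $L^C$ open intervals, these functions are analytic, $\lambda_j'\ne0$, and the real and imaginary parts of $c_j/\lambda_j'$ are monotone.

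Change variables from $k_1$ to $\lambda_j$. We find that $\mathsf m_{L',k_2}$ has a density $\rho_{L'}$, which is a sum of at most $L^C$ functions $\varphi$ or $i\varphi$. Each $\varphi$ is real, monotone on some interval, and zero outside that interval.

Let $N'=\lfloor L^{1/20}\rfloor$. Partition $\mathcal I$ into equal intervals $\mathcal J$, of length between $e^{-2N'}/2$ and $e^{-2N'}$. If $\lambda_j\in\mathcal J$, then $|c_j|\le L^C\|\mathbf 1_{\mathcal J}(H_{L'})\delta_0\|_{\ell^2}$. So (6.2), with $N'$ in place of $N$, gives
$$\int_{\mathcal J}|\varphi|\le\epsilon:=L^Ce^{-\sqrt{N'}}.$$

Let $\mathbb E$ denote averaging over the intervals of the partition. We claim that
$$\|\varphi-\mathbb E\varphi\|_{L_1(\mathcal I)}\le10\epsilon .$$
Among the intervals that meet the interval of monotonicity, the first two and the last two contribute at most $8\epsilon$. On the others the oscillations of $\varphi$ telescope. They contribute at most $|\mathcal J|(|\varphi(x_1)|+|\varphi(x_2)|)$, where $x_1,x_2$ are the two extreme endpoints. By monotonicity, $|\mathcal J|\,|\varphi(x_i)|$ is at most the integral of $|\varphi|$ over one of the two adjacent intervals. This proves the claim.

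Sum over $\varphi$, and use (6.3) to compare $\mathbb E\rho_L$ with $\mathbb E\rho_{2L}$. We obtain
$$\|\rho_L-\rho_{2L}\|_{L_1(\mathcal I)}\le L^C\big(e^{-\sqrt{N'}}+e^{2N'-\sqrt N}\big)\le1/L .\qquad∎$$

### 6.3. The Main Theorem

**Theorem 6.3.** Suppose that conditions 1)–3) hold. Then the spectrum of $H$ in $(\lambda_*,\infty)$ is purely absolutely continuous, for every phase.

*Proof.* Integrate Lemma 6.2 over $k_2$. The measures $\mathsf m_{2^j}$ are absolutely continuous, and they form a Cauchy sequence in total variation on $\mathcal I$. By (6.1), their limit coincides with $\mathsf m$ in the interior of $\mathcal I$. So $\mathsf m$ is absolutely continuous on $(\lambda_*,\infty)$.

The functions $F$ corresponding to all rectangles span a dense subspace of $L_2(\mathbb R^2)$. This proves absolute continuity. The threshold $\lambda_*$ comes from Theorem 5.2, which concerns only the resonant sets, and these do not depend on the phase. ∎

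## 7. Appendices

### 7.1. Appendix 1. Transcendence for the Hill Operator

We use the notation of Section 3.3.

**Lemma 7.1.** In a Bragg direction, the series $g(0,y)$ is not algebraic over $\mathbb C(y)$. The set $\{f=0\}\subset\mathbb C^2$ contains no algebraic curve.

*Proof.* Let $\mathcal L(e)$ be the Lyapunov exponent of $-d^2/dx^2+U$, and let $e_*$ be the bottom of its spectrum. The function $\mathcal L$ vanishes on the spectrum and is positive in the gaps. For $e<e_*$ we have $\Delta_U(e)=2\cosh(2\pi\mathcal L(e)/b)$. The Herglotz representation of the quasimomentum [14] gives
$$\frac{\mathcal L(e)}{\sqrt{e_*-e}}=1+\frac1\pi\int_{e_*}^\infty\frac{\mathcal L(\lambda)\,d\lambda}{\sqrt{\lambda-e_*}\,(\lambda-e)},\qquad e<e_* .\tag{7.1}$$

We first show that the asymptotic expansion of $\mathcal L(e)$ as $e\to-\infty$ diverges. Suppose that it converges. Then the moments of the positive measure in (7.1) grow at most geometrically. So this measure has compact support, and there are only finitely many gaps.

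For a finite-gap potential, the diagonal of the Green function is a function of $e$ times a polynomial
$$\Psi(x,e)=\sum_{j=0}^Jf_j(x)e^{J-j},\qquad f_0=1,$$
with smooth periodic coefficients; see [9]. As a product of two solutions, $\Psi$ satisfies $\Psi'''=4(U-e)\Psi'+2U'\Psi$. This means that
$$f_{j+1}'=Uf_j'+\tfrac12U'f_j-\tfrac14f_j''',\qquad0\le j\le J,\qquad f_{J+1}=0 .$$
Let $U_de^{idbx}$, $d\ge1$, be the highest term of $U$. By induction, $f_j$ is a trigonometric polynomial with highest term $c_je^{ijdbx}$, where
$$c_{j+1}=\frac{j+1/2}{j+1}\,U_d\,c_j\ne0 .$$
This contradicts $f_{J+1}=0$. So the expansion diverges.

Suppose that $\{f=0\}$ contains an algebraic curve. The coordinate $e$ is not constant on it. So the curve has a branch $\xi(e)$ over large negative $e$, and $\xi(e)=\pm i\mathcal L(e)+jb$ for some $j$. Then $\mathcal L$ is given by a convergent Puiseux series, which we have just excluded.

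At $z=0$ only the paths in $\mathbb Zn_*$ contribute to $\Sigma$, so $\Sigma$ is the perturbation series of $B(q,q^2-\sigma)$. Let $q=it$ with $t$ large, and let $|\sigma|\le1$. All denominators are at least $bt$ in modulus, and the series converges. The equation $\sigma=\Sigma$ has a unique solution $\sigma(t)$. It is real because $U$ is real, and its asymptotic expansion is $g(0,1/(it))$. At this solution $B$ has a null vector, and therefore
$$\mathcal L(-t^2-\sigma(t))=t .$$
An algebraic power series converges. So if $g(0,y)$ were algebraic, inverting the last relation would give a convergent expansion of $\mathcal L$. This is again impossible. ∎

### 7.2. Appendix 2. Propagation of Smallness along an Algebraic Curve

**Lemma 7.2.** For every $D'$ there is $c>0$ with the following property. Let $\phi:\Pi\to[-\infty,0]$ be continuous and plurisubharmonic on the unit polydisc $\Pi\subset\mathbb C^2$. Let $X$ be an algebraic curve of degree at most $D'$. Let $\gamma\subset X\cap\Pi$ be an arc starting at $0$, of diameter at least $s$, where $0<s\le1/2$. If $\phi\le-M$ on $\gamma$, then there is an arc $\gamma'\subset X\cap\Pi$, of diameter at least $c$, on which
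$$\phi\le-cM/\log(1/s).$$

*Proof.* All constants depend only on $D'$. Replacing $s$ by a small multiple of itself, we may assume that $\gamma$ lies in the ball of radius $s$ and ends on its boundary.

Let $X=\{R=0\}$, where $R$ is square-free and has norm one. Such a polynomial cannot be uniformly small on a truncated cone of fixed aperture. So there are unitary coordinates $(x_1,x_2)$ in which the projection $x_1(\gamma)$ has diameter at least $s/2$ and $\max_{|x_2|\le1/2}|R(0,x_2)|\ge c$.

For some $r\in[1/4,1/2]$ we then have $|R(0,x_2)|\ge c'$ on the circle $|x_2|=r$. Hence $R\ne0$ for $|x_1|\le4c_1$ and $|x_2|=r$. We may assume $s\le c_1$. The function
$$\psi(x_1)=\sum_{R(x_1,x_2)=0,\ |x_2|<r}\phi(x_1,x_2),$$
with roots counted by multiplicity, is subharmonic and nonpositive for $|x_1|<4c_1$. It is at most $-M$ on $x_1(\gamma)$. Seen from any point with $|x_1|\le2c_1$, this continuum has harmonic measure at least $c/\log(1/s)$. Therefore
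$$\psi\le-M':=-cM/\log(1/s)\qquad\text{for }|x_1|\le2c_1 .$$

The discriminant of $R$ in $x_2$ has boundedly many zeros. So the last disc contains a disc of radius $3c_2$ on which the roots are holomorphic functions $x_2^{(i)}(x_1)$. Put $\phi_i(x_1)=\phi(x_1,x_2^{(i)}(x_1))$.

For some $i$ we have $\phi_i\le-M'/D'$ on at least a fraction $1/D'$ of the area of the concentric disc of radius $c_2$. Apply the submean inequality on discs of radius $2c_2$. We get $\phi_i\le-M'/(4D'^2)$ on the whole disc of radius $c_2$. Take for $\gamma'$ the graph of $x_2^{(i)}$ over a diameter of this disc. ∎

## 8. List of the main notations

- $p_n$, $Q$: formula (1.2).
- $\kappa$, $h$, $\sigma$, $\sigma_n$, $A(k)$, $v$: Section 2, "The fiber operator".
- $\mathcal O(N,\Lambda)$, $\mathcal O_\beta(N,\Lambda)$: Definition 2.2. $\mathcal O^{(L)}$: Section 4.1.
- $K$: Lemma 2.3. $D$, algebraic arcs, thin sets: Section 2 and Lemma 5.1.
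- $\nu$, $q$, $z$, $N_0$, $s_0$: end of Section 2.
- Bragg directions, $y$, $\theta$, $\psi_P$, $\Sigma_P$, $g$, $g_P$, $\mathcal D$, $w$: Section 3.1.
- $U$, $B(\xi,e)$, $f$: Section 3.3.
- $\mathsf m$, $\mathsf m_L$: Section 6.1.

## References

[1] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[2] G. Binyamini, D. Novikov, *Complex cellular structures*, Ann. of Math. **190** (2019), 145–248.

[3] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. **59** (1989), 337–357.

[4] J. Bourgain, *Anderson localization for quasi-periodic lattice Schrödinger operators on $\mathbb Z^d$, $d$ arbitrary*, Geom. Funct. Anal. **17** (2007), 682–706.

[5] J. Bourgain, M. Goldstein, W. Schlag, *Anderson localization for Schrödinger operators on $\mathbb Z^2$ with quasi-periodic potential*, Acta Math. **188** (2002), 41–86.

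[6] H. Cao, Y. Shi, Z. Zhang, *Anderson localization and Hölder continuity of the integrated density of states for analytic quasiperiodic Schrödinger operators*, arXiv:2603.07180.

[7] E. I. Dinaburg, Ya. G. Sinai, *The one-dimensional Schrödinger equation with a quasiperiodic potential*, Funct. Anal. Appl. **9** (1975), 279–289.

[8] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. **146** (1992), 447–482.

[9] F. Gesztesy, H. Holden, *Soliton Equations and Their Algebro-Geometric Solutions*, Vol. I, Cambridge University Press, 2003.

[10] M. Goldstein, W. Schlag, *Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues*, Geom. Funct. Anal. **18** (2008), 755–869.

[11] Yu. Karpeshina, L. Parnovski, R. Shterenberg, *Bethe–Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schrödinger operators*, arXiv:2010.05881.

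[12] Yu. Karpeshina, R. Shterenberg, *Extended states for the Schrödinger operator with quasi-periodic potential in dimension two*, Mem. Amer. Math. Soc. **258** (2019), no. 1239.

[13] H. Krüger, *Absolutely continuous spectrum for quasi-periodic Schrödinger operators*, arXiv:1306.4395.

[14] V. A. Marchenko, I. V. Ostrovskii, *A characterization of the spectrum of Hill's operator*, Math. USSR-Sb. **26** (1975), 493–554.

[15] Yu. V. Nesterenko, *Modular functions and transcendence questions*, Sb. Math. **187** (1996), 1319–1348.

[16] J. Pila, A. J. Wilkie, *The rational points of a definable set*, Duke Math. J. **133** (2006), 591–616.

[17] J. Pila, U. Zannier, *Rational points in periodic analytic sets and the Manin–Mumford conjecture*, Rend. Lincei Mat. Appl. **19** (2008), 149–162.

[18] Y. Shi, *Absence of eigenvalues of analytic quasi-periodic Schrödinger operators on $\mathbb R^d$*, arXiv:2006.11925.

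[19] L. E. Thomas, *Time dependent approach to scattering from impurities in a crystal*, Comm. Math. Phys. **33** (1973), 335–343.

[20] Y. Yomdin, G. Comte, *Tame Geometry with Application in Smooth Analysis*, Lecture Notes in Math. **1834**, Springer, 2004.
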